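\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\oCh}{\overline{\operatorname{Ch}}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{statement}[theorem]{Statement}
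\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Isotropic Chow groups in any characteristic\\ and over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a cycle on a smooth projective variety $X$ which is numerically trivial modulo a prime $p$ becomes anisotropic after adjoining $12\dim X$ variables to the ground field. The field is arbitrary, and $p$ may be its characteristic. This extends Vishik's isotropy theorem from characteristic zero to all flexible fields. The bound also gives results over fields which are not flexible. Over a finitely generated extension of a perfect field, of transcendence degree greater than $12\dim X$, the isotropic Chow groups of $X$ are finite. If the perfect field is $\mathbb C$, they coincide with the numerical Chow groups after a finite extension.
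\end{abstract}

\section{Introduction}

Chow groups modulo a prime $p$ are often infinite, while their quotients by numerical equivalence are always finite. But numerical equivalence is defined by a pairing, and the definition does not say what a numerically trivial cycle looks like. A geometric answer was proposed by A.~Vishik in \cite{V1}. A variety is \emph{anisotropic} if $p$ divides the degrees of all its closed points. Cycles coming from such varieties are numerically trivial. Dividing by them gives the \emph{isotropic Chow groups} $\Ch^*_{k/k}$, which describe the morphisms between pure isotropic motives. The isotropy conjecture \cite[Conjecture 4.7]{V1} predicts that there are no other numerically trivial cycles when the ground field is \emph{flexible}, that is, of the form $k_0(t_1,t_2,\ldots)$.

The main theorem of \cite{V1}, Theorem 4.11, confirms this for divisors, for cycles of dimension at most $2$, and for varieties of dimension at most $5$. Vishik added further cases in \cite{V2}, and treated all dimensions in \cite[Theorem 4.12]{V3}. He showed in \cite{V4} that the analogue modulo higher powers of $p$ is false. These papers work in characteristic zero and depend on resolution of singularities. The proofs use as many of the variables $t_i$ as certain linear systems require, and give no estimate for this number.

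Our Main Theorem \ref{main} removes the restriction on the characteristic and supplies a linear estimate. For any field $k$, any prime $p$, and any smooth projective $X$ of dimension $D$, every numerically trivial class on $X$ becomes anisotropic over $k(t_1,\ldots,t_{12D})$. So the isotropy conjecture holds for every flexible field, every prime and every dimension (Corollary \ref{flexible}). This includes $p=\operatorname{char}k$, where alterations cannot replace resolution. In this case we rely on the Hopkins--Morel isomorphism at the characteristic, proved in the recent preprint \cite{BH} of T.~Bachmann and M.~Hopkins.

Because the bound depends only on $D$, it can be applied to varieties whose equations already involve all the available variables. Let $K$ be finitely generated, of transcendence degree greater than $12D$, over a perfect field $k_0$. We show in Theorem \ref{function} that for every smooth projective $K$-variety $X$ of dimension $D$ the dimension of $\Ch^r_{K/K}(X)$ is at most the Betti number $b_{2r}(X)$. If $k_0$ has infinite transcendence degree, for instance if $k_0=\mathbb C$, then the isotropy conjecture holds for $X$ over all sufficiently large finite extensions of $K$.

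Three ideas in the proof are taken from Vishik. The first is that the generic member of a linear family has no more cycles than the ambient variety \cite[Statements 3.1, 6.3]{V1}; compare \cite{CTL}. The other two are to lift the cycle to a cobordism class with numerically trivial characteristic classes, and to make a normal bundle extend to the ambient variety \cite[\S4]{V3}. In place of resolution we use the Pontryagin--Thom construction. After a few variables are adjoined, a projective variety becomes affine on removing an anisotropic subset. On an affine variety, maps to a motivic sphere are given by morphisms to a quadric \cite{AHW,As}, and these can be put in general position. The bound is linear because the Hilbert scheme of $2d$ points in the plane has dimension $4d$ and approximates the infinite Grassmannian up to codimension $d$.

Section \ref{s-main} states the Main Theorem, and Section \ref{s-proof} proves it. Function fields are treated in Section \ref{s-function}. Section \ref{s-aux}, which is independent of Sections \ref{s-main}--\ref{s-function}, contains the facts about cellular spectra and general position used along the way.

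\subsection{Notations and conventions}

The field $k$ and the prime $p$ are arbitrary. Varieties and schemes over a field are quasi-projective. We write $\Ch=\CH/p$. A class in $\Ch(X)$ is \emph{anisotropic} if it is a proper push-forward from an anisotropic scheme, and $\Ch_{k/k}(X)$ is the quotient by these classes \cite[Definition 2.15, Proposition 2.16]{V1}. For $X$ smooth projective, $u$ is \emph{numerically trivial} if $\deg(uy)=0\in\FF_p$ for all $y\in\Ch(X)$. The quotient by these classes is $\Ch_{Num}(X)$.

If $E/k$ is purely transcendental, then $\Ch(T)\to\Ch(T_E)$ is onto for every $T$. So such extensions preserve numerical triviality, and the anisotropy of projective schemes.

We write $\LL=\ZZ[a_1,a_2,\ldots]$ for the Lazard ring, $H\ZZ$ for the motivic cohomology spectrum, and $\Th_U(\xi)$ for the Thom space or spectrum of a (virtual) bundle $\xi$ on $U$.

\subsection{Results from motivic homotopy theory}

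Besides homotopy purity and Thom isomorphisms, we use the following results. They hold over every field.

\begin{itemize}
\item[(H1)] (Morel; see \cite[\S\S2--3]{Ho}.) If $A$ is $n$-connective for the homotopy $t$-structure and $X$ is smooth, then $[\Sigma^{a,b}X_+,A]=0$ for $a-b+\dim X<n$. The sphere $S^{a,b}$ is $(a-b)$-connective, and $\MGL$ is $0$-connective.

\item[(H2)] (\cite[\S1.2]{BH}.) The orientation of $H\ZZ$ induces an equivalence $\MGL/(a_1,a_2,\ldots)\simeq H\ZZ$. For $p\neq\operatorname{char}k$ we need this only with the exponential characteristic inverted, which is the main theorem of \cite{Ho}.

\item[(H3)] Ring maps from $\MGL$ to a commutative ring spectrum $A$ correspond bijectively to orientations of $A$ \cite{PPR}. Let $A$ be oriented, $\chi:\MGL\to A$ any ring map, and $\pi:X\to\Spec k$ smooth projective. Then $\chi(\pi_*z)=\pi_*(\chi(z)\cdot\mathrm{Td})$, where $\mathrm{Td}$ is a characteristic class of $T_X$ with constant term $1$ \cite[Theorem 2.5.4]{Pa}.

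\item[(H4)] For $G$ smooth projective, $\Th_G(\gamma)$ has strong dual $\Th_G(-\gamma-T_G)$ (see \cite[\S2.1]{BKWX}). A stable map from a compact pointed motivic space to a sphere comes from a map of spaces after finitely many $S^{2,1}$-suspensions \cite[Theorem 5.2]{Vo}.

\item[(H5)] For $m\geq1$ the quadric $Q_{2m}=\{\sum_{i=1}^m x_iy_i=z(1-z)\}$ is $\AAA^1$-equivalent to $S^{2m,m}$, and $\CH^m(Q_{2m})=\ZZ$ is generated by the class of $\{x_1=\ldots=x_m=z=0\}$ \cite{ADF}. Every map from a smooth affine variety to $Q_{2m}$ in the $\AAA^1$-homotopy category is represented by a morphism of schemes \cite[Theorem 2]{As}.
\end{itemize}

\section{Numerical equivalence and isotropy}\label{s-main}

By the projection formula, anisotropic classes are numerically trivial. Our main result is a converse.

\begin{theorem}\label{main}
Let $k$ be any field, $p$ any prime, and $X$ a smooth projective $k$-variety of dimension $D$. Then every numerically trivial class in $\Ch^*(X)$ becomes anisotropic over $k(t_1,\ldots,t_{12D})$.
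\end{theorem}

\begin{corollary}\label{flexible}
Let $k$ be a flexible field of any characteristic. Then $\Ch^*_{k/k}(X)=\Ch^*_{Num}(X)$ for every prime $p$ and every smooth projective $k$-variety $X$.
\end{corollary}

\begin{proof}
Write $k=k_0(t_1,t_2,\ldots)$ and $k_n=k_0(t_1,\ldots,t_n)$. The variety $X$ and a given numerically trivial class are defined over some $k_n$, and the class is numerically trivial there. So it is anisotropic over $k_{n+12D}$, and hence over $k$.
\end{proof}

\begin{remark}
In \cite{V3} anisotropic classes are required to come from \emph{smooth} projective varieties. Over a flexible field this makes no difference. Let $T\subset\PP^n\subset\PP^{2n+1}$ be anisotropic and cut out by forms of degree less than $l$, where $p\mid l$. Let $Q$ be the generic hypersurface of degree $l$ through $T$. It is smooth, since a singularity at a given geometric point imposes $2n+2$ conditions off $T$ and at least $n+1$ conditions on $T$. It is anisotropic by the proof of \cite[Statement 3.1]{V1}, which works in any characteristic. Taking unused variables $t_i$ as parameters, we get $Q$ over $k$. Finally, a map $T\to X$ factors through $X\times Q$.
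\end{remark}

\begin{remark}
For cycles of dimension $d$, the proof uses only $D+10d+O(\log D)$ variables if the integer $j$ below is taken minimal with $p^j>e$. At least one variable is needed in general \cite[Remark 4.8]{V1}. We do not know whether the number must grow with $D$.
\end{remark}

\section{The proof of the Main Theorem}\label{s-proof}

We may assume that $X$ is connected and $u\in\Ch_d(X)$. If $d=D$ and $u\neq0$, numerical triviality of $u$ says that $X$ itself is anisotropic. So let $d<D$, and put
$$
r=D-d,\qquad e=D+10d+1,\qquad j=D+8,\qquad F=k(t_1,\ldots,t_j).
$$
Then $e<p^j$ and $j+e+1\leq12D$. The constructions below apply to any $u$. Its numerical triviality is used only in Proposition \ref{anis}.

\subsection{Negligible schemes}

Let $P\subset\PP^{p^j-1}_F$ be the hypersurface $\sum_\nu t^\nu y_\nu^p=0$, where $\nu$ runs over $\{0,\ldots,p-1\}^j$. Let $F'=F[y]/(y^p-t_1y-t_1)$. This is a separable field extension of degree $p$. Put $\Pi=P\sqcup\Spec F'$.

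\begin{definition}
A scheme over $F$ is \emph{negligible} if $\Pi$ has a point over each of its residue fields. An $F$-variety is \emph{almost projective} if it is open in a projective scheme, with negligible complement.
\end{definition}

Finite unions of negligible subschemes are negligible, and so is any scheme mapping to a negligible one.

\begin{lemma}\label{neg}
Negligible schemes are anisotropic. Every $F$-variety $U$ of dimension at most $e$ contains an affine open subset with negligible complement.
\end{lemma}

\begin{proof}
For the first claim it suffices to see that $P$ is anisotropic. Otherwise $P$ has a point over an extension of $k((t_1))\cdots((t_j))$ of degree $n$ prime to $p$. The henselian valuation with group $\ZZ^j$ extends to it with values in $\frac1n\ZZ^j$. So the non-zero terms $t^\nu y_\nu^p$ have distinct values, and their sum is not zero.

For the second claim, take a projective closure $\overline U$. After a blow-up, $\overline U\setminus U$ is the support of a Cartier divisor. Choose a finite morphism $\overline U\to\PP^{p^j-1}$, and let $P'$ be the preimage of $P$. Then $P'$ is negligible and $\overline U\setminus P'$ is affine. Removing a Cartier divisor from it, we see that $U\setminus P'$ is affine.
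\end{proof}

Let $\oCh(U)$ be the quotient of $\Ch(U)$ by the proper push-forwards from negligible schemes. In particular, $\oCh(\Spec F)=\FF_p$. By refined intersection theory \cite[\S8.1]{Fu}, products and pull-backs for smooth varieties descend to $\oCh$.

Restriction to an open subset $U'\subset U$ with negligible complement is an isomorphism on $\oCh$. This follows from the localization sequence, since a negligible closed subscheme of $U'\times\PP^n$ has negligible closure in $U\times\PP^n$.

Now let $g:U\to V$ be any morphism with $U$ almost projective. The closure of its graph in $\overline U\times V$ is proper over $V$, and contains $U$ with negligible complement. So we get $g_*:\oCh(U)\to\oCh(V)$. It is given on cycles by the usual formula, so it is functorial. For $U$ and $V$ smooth it satisfies the projection formula. In particular, zero-cycles on $U$ have a degree in $\FF_p$, which is invariant under rational equivalence.

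\subsection{Lifting to cobordism}

The next lemma is a standard consequence of (H2).

\begin{lemma}\label{HM}
For $V$ smooth over a field, $\Ch^*(V)=\MGL^{2*,*}(V)/(p,a_1,a_2,\ldots)$.
\end{lemma}

\begin{proof}
Put $A_i=\MGL/(a_1,\ldots,a_i)$. We claim that $A_i^{2n+1,n}(V)=0$ for all $i$ and $n$. For $n\geq\dim V$ this is (H1). In general, descending induction on $n$ shows that the first term of the exact sequence
$$
A_{i-1}^{2(n+i)+1,n+i}(V)\longrightarrow A_{i-1}^{2n+1,n}(V)\longrightarrow A_i^{2n+1,n}(V)
$$
vanishes. So the groups $A_i^{2n+1,n}(V)$ inject into their colimit, which is $H^{2n+1,n}(V,\ZZ)=0$ by (H2). The claim gives $A_i^{2*,*}(V)=A_{i-1}^{2*,*}(V)/a_i$. Now pass to the colimit and reduce modulo $p$.
\end{proof}

Put $H=H\ZZ/p$, and let $\theta:\MGL\to H$ be its orientation. Let
$$
c=\sum_I c_I\,\mathbf b^I:\MGL\longrightarrow H\wedge\MGL=H[b_1,b_2,\ldots]
$$
be the Hurewicz map. Its components $c_I$ are the products of the Thom class with the monomial symmetric functions of the Chern roots, and $c_0=\theta$. The following is a version of \cite[Propositions 4.1, 4.3]{V3}.

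\begin{proposition}\label{lift}
There is a ring homomorphism $S=\sum_I S_I\mathbf b^I:\Ch^*(V)\to\Ch^*(V)[\mathbf b]$, defined for all smooth $V$ and commuting with pull-backs and field extensions, such that:
\begin{itemize}
\item[$(1)$] every $y\in\Ch^n(V)$ has a lift $x\in\MGL^{2n,n}(V)$ with $c(x)=S(y)$;
\item[$(2)$] if $V$ is projective and $y$ is numerically trivial, then so are all $S_I(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathfrak a$ be the kernel of $c:\LL\to\FF_p[\mathbf b]$. The universal formal group law has zero $p$-series over $\LL/\mathfrak a$. So its canonical $p$-typification is the additive law \cite[A2.1.18, A2.2.4]{Ra}. Lift the resulting homogeneous strict isomorphism to a homogeneous series $g(\zeta)=\zeta+\ldots$ over $\LL$. By (H3), there is a ring endomorphism $\rho$ of $\MGL$, defined over the prime field, which sends the orientation $\zeta$ to $g(\zeta)$. We have $\theta\rho=\theta$, since both maps give the same orientation. Also $\rho(a_i)\in\mathfrak a$, by the choice of $g$.

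Thus $c\rho$ kills $p$ and all $a_i$. By Lemma \ref{HM}, $c\rho=S\theta$ for a unique $S$. If $\theta(x')=y$, then $x=\rho(x')$ satisfies (1).

For $V$ projective, (H3) gives $\deg(S(z)\,\mathrm{Td})=\deg z$ for all $z\in\Ch(V)$. If $y$ is numerically trivial, then $\deg(S(y)S(z)\,\mathrm{Td})=\deg(yz)=0$. But $S(z)\,\mathrm{Td}-z$ involves only classes of greater codimension than $z$. So the elements $S(z)\,\mathrm{Td}$ generate $\Ch^*(V)[\mathbf b]$ over $\FF_p[\mathbf b]$, and (2) follows.
\end{proof}

\begin{definition}
A \emph{model} of $u$ is a triple $(W,f,v)$, where $W$ is a smooth almost projective $F$-variety, $f:W\to X_F$ is a morphism and $v\in\Ch_d(W)$, such that for some classes $y_I$
$$
f_*v=\pm u_F\ \text{ in }\oCh(X_F),\qquad v=\sum_I f^*S_I(u_F)\cdot y_I\ \text{ in }\oCh(W).
$$
\end{definition}

A model remains a model after removing a negligible closed subset. If $f=f'g$, where $g:W\to W'$ and $W'$ is smooth almost projective, then $(W',f',g_*v)$ is a model too, by the projection formula.

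\subsection{Constructing a smooth representative}

Let $G=\Hilb^{2d}(\PP^2)$. It is smooth projective of dimension $4d$, and contains the open subset $G_0=\Hilb^{2d}(\AAA^2)$. Let $\gamma$ be the difference of the tautological bundle and the trivial bundle of rank $2d$.

\begin{lemma}\label{model1}
There is a stable map $\alpha:\Th_{X\times G}(-\gamma-T_G)\to S^{2r,r}$ with the following property. If $w\in\Ch^{r+4d}(X\times G)$ corresponds to the cohomology class of $\alpha$ under the Thom isomorphism, then $((X\times G)_F,\pr_X,w_F)$ is a model of $u$.
\end{lemma}

\begin{proof}
Let $x:X_+\to\Sigma^{2r,r}\MGL$ be the lift of $u$ from Proposition \ref{lift}. By Statement \ref{hilb}, we may alter $x$, without changing $c(x)$, so that it factors through $\Sigma^{2r,r}\Th_{G_0}(\gamma)$. Let $\tilde x:X_+\to\Sigma^{2r,r}\Th_G(\gamma)$ be the resulting map, and let $\alpha$ correspond to it by the duality (H4).

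As $G$ is cellular, $H\ZZ\wedge\Th_G(\gamma)$ is a finite sum of modules $\Sigma^{2i,i}H\ZZ$. Let $\sigma_\lambda$ be a homogeneous basis of $H^{2*,*}(\Th_G(\gamma),\ZZ)$, with $\sigma_0$ the Thom class. The dual basis $\sigma_\lambda^\vee$ for the dual spectrum is a basis of $\CH_*(G)$, and
$$
w=\sum_\lambda\tilde x^*(\sigma_\lambda)\times\sigma_\lambda^\vee .
$$
Here $\sigma_0^\vee$ generates $\CH_0(G)=\ZZ$, and the other $\sigma_\lambda^\vee$ have positive dimension. So $\pr_{X*}w=\pm\theta(x)=\pm u$. By Statement \ref{hilb}, the Chern classes of $\gamma$ generate $\CH^*(G_0)$. Hence each $\tilde x^*(\sigma_\lambda)$ is, modulo $p$, a linear combination of the classes $c_I(x)=S_I(u)$.
\end{proof}

We now apply the Pontryagin--Thom construction to $\alpha$. We realize the suspensions by elliptic curves, because their tangent bundles are trivial. Fix an elliptic curve $C$ over $F$ and a finite map $C\to\PP^1$. Let $C^\circ$ be the complement of the preimage of the closed point $\Spec F'\subset\PP^1$. It is affine and almost projective, and contains the origin $0$.

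\begin{lemma}\label{model2}
There are a model $(M,f,v)$ of $u$ with $\dim M=D+8d$, an integer $q$, and a smooth closed subscheme $Z\subset M\times(C^\circ)^q$ of pure dimension $d$ with stably trivial normal bundle, such that $\pr_{M*}[Z]=v$ in $\oCh(M)$.
\end{lemma}

\begin{proof}
By Lemma \ref{neg}, choose an affine open $G_1\subset G_F$ with negligible complement. By Serre's splitting theorem, the class $8d-\gamma-T_G\in K_0(G_1)$ is that of a vector bundle $\xi$ of rank $4d$. Put $U=X_F\times G_1$. By (H4) and (H5), for large $q$ the restriction of $\alpha_F$ comes from a map of spaces
$$
\Th_U(\xi\oplus\cO^q)\longrightarrow Q_{2m},\qquad m=r+8d+q .
$$

Let $\sigma:U\to M^+=X_F\times\PP(\xi\oplus\cO)$ be the zero section, with normal bundle $\xi$. The variety $M^+$ is almost projective. Choose an affine open $M\subset M^+$ with negligible complement, and put $v=(\sigma_*w_F)|_M$. This gives a model.

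By purity for $\sigma(U)\times\{0\}^q\subset M^+\times C^q$, we get a map
$$
M\times(C^\circ)^q\longrightarrow\Th_U(\xi\oplus\cO^q)\longrightarrow Q_{2m}
$$
in the $\AAA^1$-homotopy category. It pulls the generator of $\CH^m(Q_{2m})$ back to $\pm v\times[0]^{\times q}$ modulo $p$. Its source is smooth affine of dimension $m+d$, so by (H5) it is represented by a morphism of schemes. Statement \ref{transversal} now provides $Z$. We change the sign of $v$ if necessary.
\end{proof}

We have no control over $q$. So the next step is to embed $Z$ in a smaller variety.

\begin{lemma}\label{model3}
The class $u$ has a model $(W,f,[Z_W])$, where $W$ is affine of dimension $e$, and $Z_W\subset W$ is a smooth closed subscheme of pure dimension $d$ whose normal bundle extends to a vector bundle on $W$.
\end{lemma}

\begin{proof}
Take $M$, $v$ and $Z$ from Lemma \ref{model2}, and put $a=2d+1$. Let $Z_1$ be the closure of $Z$ in $M\times C^q$. By Statement \ref{projection} there is a radicial morphism $\iota:Z_1\to\PP^a$, unramified on $Z$, with $\iota^*\cO(1)$ a $p$-th power. Then
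$$
g=(\pr_M,\iota):Z_1\longrightarrow M\times\PP^a
$$
is proper and radicial. Put $\Delta=g(Z_1\setminus Z)$.

The residue field of each point of $Z_1\setminus Z$ contains $F'$, and is purely inseparable over the residue field of its image. Since $F'/F$ is separable, the latter field also contains $F'$. So the closed subset $\Delta$ is negligible. The map $Z\to(M\times\PP^a)\setminus\Delta$ is proper, radicial and unramified, so it is a closed immersion. Its target has dimension $e$. Let $W$ be an affine open subset of the target with negligible complement, and put $Z_W=Z\cap W$.

Let $h$ be the hyperplane class of $\PP^a$. Every class $z$ on $M\times\PP^a$ equals $\sum_i\pr_{M*}(h^iz)\times[\PP^i]$. Since $g^*h=0$ modulo $p$, we get $g_*[Z]=v\times[\mathrm{pt}]$ in $\oCh$. This is the push-forward of $v$ along a constant section $M\to M\times\PP^a$. So $[Z_W]$ gives a model.

Finally, $T_Z$ is stably isomorphic to the pull-back of $T_M$, because $T_C$ is trivial. So the normal bundle of $Z_W$ is stably isomorphic to the restriction of $T_{\PP^a}\oplus\cO^{e-d-a}$. Both have rank $e-d>d$, and $Z_W$ is affine of dimension $d$. By Bass's cancellation theorem \cite[Chapter IV]{Ba} they are isomorphic.
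\end{proof}

\subsection{The generic deformation}

Apply Statement \ref{family} to the model of Lemma \ref{model3}, and write $v=[Z_W]$. We get a closed subscheme $\cY\subset W\times\AAA^{e+1}$ of pure codimension $e-d$ and an open subset $W'\subset W$ such that:
\begin{itemize}
\item[(Y1)] $[\cY]=\pr_W^*v$;
\item[(Y2)] the part $\cY'$ of $\cY$ lying over $W'$ is a torsor under a vector bundle on $W'$;
\item[(Y3)] $\dim(\cY\setminus\cY')\leq e$.
\end{itemize}

Choose a projective closure $\overline W$, with negligible boundary $\partial W$, to which $f$ extends. Extend $v$ to a class on $\overline W$. Its push-forward to $X_F$ differs from $\pm u_F$ by a push-forward from some negligible projective scheme $T_0$. Put
\begin{equation}\label{T}
T=\bigl(\cY\cup(\partial W\times\AAA^{e+1})\bigr)\ \sqcup\ (T_0\times\AAA^{e+1}),
\end{equation}
where the first union is taken in $\overline W\times\AAA^{e+1}$. Then $T$ is projective over $\AAA^{e+1}_F$. By (Y1) and the localization sequence, the pull-back of $u$ to $X_F\times\AAA^{e+1}$ is a push-forward from $T$.

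\begin{proposition}\label{anis}
If $u$ is numerically trivial, then the generic fibre of $T\to\AAA^{e+1}_F$ is anisotropic.
\end{proposition}

\begin{proof}
Let $E=F(\AAA^{e+1})$. The schemes $(\partial W)_E$ and $(T_0)_E$ are anisotropic. It remains to consider the generic fibre $Y\subset W_E$ of $\cY$. By (Y3) it is also the generic fibre of $\cY'$. By (Y2) and localization, the maps
$$
\Ch^d(W)\longrightarrow\Ch^d(\cY')\longrightarrow\Ch^d(Y)=\Ch_0(Y)
$$
are onto. So the class of a closed point $y\in Y$ comes from some $z\in\Ch^d(W)$. By (Y1) and the projection formula, $[y]=(zv)_E$ in $\Ch_0(W_E)$. Therefore, in $\FF_p$,
$$
\deg y=\deg(zv)=\sum_I\deg\bigl(S_I(u_F)\cdot f_*(zy_I)\bigr).
$$
This is zero by Proposition \ref{lift}(2).
\end{proof}

So a numerically trivial $u$ is anisotropic over $E$. This field is purely transcendental over $k$, of degree $j+e+1\leq12D$. Theorem \ref{main} is proved. \qed

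\section{Function fields}\label{s-function}

In this section $k_0$ is a perfect field, $K/k_0$ is finitely generated, and $X$ is a smooth projective $K$-variety of dimension $D$. Given $u\in\Ch(X)$, choose a smooth connected $k_0$-variety $B$ with function field $K$, a smooth projective $\cX\to B$ with generic fibre $X$, and an extension $\tilde u\in\Ch(\cX)$ of $u$. For $\beta\in B$, let $u_\beta$ be the restriction of $\tilde u$ to the fibre over the residue field $\kappa(\beta)$.

\begin{proposition}\label{dense}
Suppose that $u_\beta$ is numerically trivial for a Zariski dense set of points $\beta\in B$ of codimension greater than $12D$. Then $u$ is anisotropic over $K$.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected and $0\neq u\in\Ch_d(X)$. We first find $N\leq12D$, a dense open $O\subset B\times\AAA^N$, and a projective morphism $\cT\to\cX\times_BO$ such that:
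\begin{itemize}
\item[(a)] the pull-back of $\tilde u$ to $\cX\times_BO$ is a push-forward from $\cT$;
\item[(b)] if $u_\beta$ is numerically trivial and the generic point $\tilde\beta$ of $\beta\times\AAA^N$ lies in $O$, then the fibre $\cT_{\tilde\beta}$ is anisotropic.
\end{itemize}
If $d=D$, take $N=0$ and $\cT=\cX$. Otherwise carry out the construction of Section \ref{s-proof} with $k=K$, so that $F$ is the function field of $B\times\AAA^j$. The final model, the identities in its definition, $\cY$ and $T_0$ involve finitely many schemes, morphisms, cycles and rational equivalences over $F$. A negligible scheme is a finite union of locally closed subschemes mapping to $\Pi$, and the equations of $\Pi$ are defined over $\ZZ[t_1,\ldots,t_j]$. So all these data extend over a dense open $O_1\subset B\times\AAA^j$, with $S_I(\tilde u)$ extending $S_I(u)$.

After shrinking $O_1$, the extension of $W$ is smooth over it, that of $\cY$ is flat over it, and (Y2), (Y3) hold on each fibre. Put $N=j+e+1$ and $O=O_1\times\AAA^{e+1}$, and define $\cT$ by (\ref{T}). This gives (a). Now restrict the data to the generic point of $\beta\times\AAA^j$. Since $S$ commutes with pull-backs, we obtain a model of $u_\beta$ over $\kappa(\beta)(t_1,\ldots,t_j)$ together with a family satisfying (Y1)--(Y3). So (b) follows from the proof of Proposition \ref{anis}.

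Choose $\beta$ from our dense set in the image of $O$. Then $\tilde\beta\in O$. The local ring of $B$ at $\beta$ is regular of dimension $n>N$. The order of vanishing at $\beta$ defines a discrete valuation ring $R\subset K$ with residue field $\kappa(\beta)(\tau_1,\ldots,\tau_{n-1})$. Lifts of $\tau_1,\ldots,\tau_N$ to $R$ give a map $\Spec R\to B\times\AAA^N$. It sends the closed point to $\tilde\beta$, so it lands in $O$.

The special fibre of $\cT_R$ is a purely transcendental base change of $\cT_{\tilde\beta}$, and so is anisotropic. Specialization of zero-cycles preserves degrees, so the generic fibre of $\cT_R$ is anisotropic as well. Pulling (a) back to our $K$-point of $O_K$, we see that $u$ is a push-forward from this fibre.
\end{proof}

Let $b_i(X)$ be the $\ell$-adic Betti numbers of $X_{\overline K}$, for a prime $\ell\neq\operatorname{char}K$.

\begin{theorem}\label{function}
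Suppose that the transcendence degree of $K/k_0$ is greater than $12D$.
\begin{itemize}
\item[$(1)$] We have $\dim_{\FF_p}\Ch^r_{K/K}(X)\leq b_{2r}(X)$ for all $r$.
\item[$(2)$] Suppose also that $k_0$ has infinite transcendence degree over its prime field. Then every class in $\Ch^*(X)$ which is numerically trivial over $\overline K$ is anisotropic over $K$. Moreover, there is a finite extension $L_0/K$ such that $\Ch^*_{L/L}(X_L)=\Ch^*_{Num}(X_L)$ for all finite $L/L_0$.
\end{itemize}
\end{theorem}

\begin{proof}
All closed points of $B$ have codimension greater than $12D$.

(1) Over an algebraically closed field, integral cycles of codimension $r$ modulo numerical equivalence form a free abelian group of rank at most $b_{2r}$ \cite[Theorem 3.5]{Kl}. The group $\Ch^r_{Num}(\cX_\beta)$ is a subquotient of this group for the geometric fibre. So its dimension is at most $b_{2r}(X)$.

Take $b_{2r}(X)+1$ classes in $\Ch^r(X)$ and extend them to $\cX$. At each closed point of $B$, some non-trivial linear combination of them is numerically trivial. There are only finitely many combinations, so one of them occurs at a dense set of points. It is anisotropic by Proposition \ref{dense}.

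(2) The triple $(B,\cX,\tilde u)$ descends to a triple $(B_1,\cX_1,\tilde u_1)$ over a finitely generated subfield $k_1\subset k_0$. Since $k_0/k_1$ has infinite transcendence degree, the closed points $\beta\in B$ lying over the generic point of $B_1$ are dense. For such $\beta$, the class $u_\beta$ over $\overline{\kappa(\beta)}$ and the class $u_{\overline K}$ are base changes of the same class over $\overline{k_1(B_1)}$. By specialization of cycles, numerical triviality is unchanged by extensions of algebraically closed fields. So if $u_{\overline K}$ is numerically trivial, then so are all these $u_\beta$, and Proposition \ref{dense} applies.

Finally, choose $L_0$ over which generators of the finite group $\Ch^*_{Num}(X_{\overline K})$ are defined. For $L\supset L_0$, a numerically trivial class on $X_L$ stays so over $\overline K$. It is anisotropic by what we just proved, applied to $L$.
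\end{proof}

\begin{remark}
Part (1) applies to every finitely generated field of transcendence degree greater than $12D$ over its prime field. We have not proved that one can take $L_0=K$ in part (2). By Proposition \ref{dense}, it would suffice to know that numerical triviality over $K$ survives specialization to a dense set of points of codimension greater than $12D$.
\end{remark}

\section{Auxiliary results}\label{s-aux}

\subsection{Cellular spectra and the Hilbert scheme}

Call a spectrum \emph{even} if it is a finite iterated extension of spheres $S^{2i,i}$ with $i\geq0$. Call a smooth variety \emph{cellular} if it has a closed filtration whose strata are affine spaces. By purity, the Thom spectrum of a virtual bundle of rank zero on a cellular variety is even.

Let $\Lambda$ be the commutative ring of endomorphisms of the sphere spectrum. It acts on motivic cohomology through a homomorphism $\rk:\Lambda\to H^{0,0}(k,\ZZ)=\ZZ$.

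\begin{statement}\label{cells}
Let $g:A\to A'$ be a map of even spectra inducing isomorphisms on $H^{2i,i}(-,\ZZ)$ for $i\leq d$. Let $X$ be smooth of dimension $r+d$, and let $x:X_+\to\Sigma^{2r,r}A'$. Then $\delta x$ lifts to $\Sigma^{2r,r}A$ for some $\delta\in\Lambda$ with $\rk\delta=1$.
\end{statement}

\begin{proof}
By (H1), $[S^{2i,i},\Sigma S^{2l,l}]=0$ for $l\geq i$. So the cells can be reordered to give a filtration $A_{\leq i}$ of $A$ in which $A_{\leq i}/A_{\leq i-1}$ is a sum of copies of $S^{2i,i}$. The same holds for $A'$. The quotient $A'/A'_{\leq i}$ is $(i+1)$-connective. So by (H1), $x$ lifts to $\Sigma^{2r,r}A'_{\leq d}$, and $g$ induces compatible maps $A_{\leq i}\to A'_{\leq i}$ for $i\leq d$.

On the $i$-th graded piece $g$ is a matrix over $\Lambda$. The filtrations split after smashing with $H\ZZ$, since $H^{2n+1,n}(k,\ZZ)=0$. Hence applying $\rk$ to this matrix gives the transpose of $g^*$ on $H^{2i,i}$. So the matrix is square, and its determinant $\delta_i$ has $\rk\delta_i=\pm1$. The map $A_{\leq d}\to A'_{\leq d}$ becomes an equivalence after inverting $\prod_{i\leq d}\delta_i^2$. Since $X_+$ is compact, a power of this element can serve as $\delta$.
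\end{proof}

Recall that $G_0=\Hilb^{2d}(\AAA^2)\subset G=\Hilb^{2d}(\PP^2)$, and that $\gamma$ is the tautological bundle minus its rank.

\begin{statement}\label{hilb}
The varieties $G$ and $G_0$ are cellular, and $\CH^*(G_0)$ is generated by the Chern classes of $\gamma$. If $X$ is smooth of dimension $r+d$ and $x\in\MGL^{2r,r}(X)$, then for some $\delta\in\Lambda$ with $\rk\delta=1$ the class $\delta x$ factors through the Thom class $\Sigma^{2r,r}\Th_{G_0}(\gamma)\to\Sigma^{2r,r}\MGL$.
\end{statement}

\begin{proof}
We use two theorems of Ellingsrud and Str\o mme. First, $\Hilb^n(\PP^2)$ and $\Hilb^n(\AAA^2)$ are cellular, and the rank of $\CH^i(\Hilb^n(\AAA^2))$ is the number of partitions of $i$ into at most $n-i$ parts \cite{ES1}. Second, the ring $\CH^*(\Hilb^n(\PP^2))$ is generated by the Chern classes of the tautological bundles $\cO(l)^{[n]}$ \cite{ES2}. The cells are the Bia\l ynicki-Birula cells of a split torus action with isolated fixed points on a smooth projective $\ZZ$-scheme. So they exist over $\ZZ$ \cite{He}, and by specialization both results hold over every field.

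As $\cO(1)$ is trivial on $\AAA^2$, the Chern classes of $\gamma$ give a surjection $\ZZ[c_1,c_2,\ldots]\to\CH^*(G_0)$. With $n=2d$, the ranks agree in degrees $i\leq d$. So the map is an isomorphism in these degrees.

The spectrum $\MGL$ is a filtered colimit of Thom spectra $A'$ over finite Grassmannians. By compactness, both $x$ and the Thom class of $A=\Th_{G_0}(\gamma)$ factor through one of them. We may take it so large that its Chow ring agrees with $\ZZ[c_1,c_2,\ldots]$ in degrees at most $d$. Now Statement \ref{cells} applies to $A\to A'$.
\end{proof}

\subsection{General position results}

In this subsection the ground field is infinite, and $W$ is a smooth equidimensional variety.

An \emph{orthogonal pair} of rank $m$ on $W$ consists of a bundle $\cE$ of rank $m+1$ and sections $\varphi$ of $\cE$ and $\psi$ of $\cE^\vee$, without common zeros, such that $\langle\varphi,\psi\rangle=0$. The zero scheme $Z(\varphi)$ is closed in $W$ and lies in the open set $W_\psi=\{\psi\neq0\}$. On $W_\psi$, we can view $\varphi$ as a section of the rank $m$ bundle $\psi^\perp\subset\cE$.

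The \emph{class of the pair} is the image in $\CH^m(W)$ of the localized top Chern class of this section \cite[\S14.1]{Fu}. It commutes with pull-backs, and it equals $[Z(\varphi)]$ when $Z(\varphi)$ has codimension $m$. For example, by (H5), the pair
\begin{equation}\label{pair}
\varphi=(x,-z),\qquad\psi=(y,1-z)
\end{equation}
on $Q_{2m}$ has as its class the generator of $\CH^m(Q_{2m})$.

For a section $\omega$ of $\Lambda^2\cE$, write $\omega\psi$ for the contraction. Then $(\varphi-\omega\psi,\psi)$ is again an orthogonal pair. It has the same class, by homotopy invariance applied to $\varphi-\lambda\omega\psi$ on $W\times\AAA^1$. By exactness of the Koszul complex, the map $\Lambda^2\cE\to\psi^\perp$, $\omega\mapsto\omega\psi$, is onto over $W_\psi$.

\begin{statement}\label{transversal}
Let $W$ be affine of dimension $m+d$, with $d\geq0$, and let $g:W\to Q_{2m}$ be a morphism. Then the pull-back of the generator of $\CH^m(Q_{2m})$ is the class of a smooth closed subscheme of pure dimension $d$ with stably trivial normal bundle.
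\end{statement}

\begin{proof}
Pull back the pair (\ref{pair}). Embed $W$ in an affine space, and let $\Omega$ be the space of alternating matrices $\omega$ whose entries are polynomials of degree at most one. The sections $\omega\psi$ span the $1$-jets of $\psi^\perp$ at every geometric point of $W_\psi$. At such a point, consider those $\omega$ for which $\varphi-\omega\psi$ vanishes and has non-surjective differential. They form a subset of codimension $m+(d+1)>\dim W$ in $\Omega$. So for general $\omega$ the scheme $Z(\varphi-\omega\psi)$ is smooth of codimension $m$. Its normal bundle is the restriction of $\psi^\perp=\ker(\cO^{m+1}\to\cO)$.
\end{proof}

The first step of the next proof goes back to Mohan Kumar \cite{MK}; see also \cite{AF}.

\begin{statement}\label{family}
Let $W$ be affine of dimension $e$. Let $Z\subset W$ be a smooth closed subscheme of pure dimension $d$ whose normal bundle extends to a bundle $V$ on $W$ of rank $m=e-d$. Then there are a closed subscheme $\cY\subset W\times\AAA^{e+1}$ of pure codimension $m$ and an open $W'\subset W$ satisfying {\rm(Y1)--(Y3)} with $v=[Z]$.
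\end{statement}

\begin{proof}
Let $J$ be the ideal of $Z$. Lift $V^\vee\to J/J^2$ to a map $x:V^\vee\to J$, with image $J_0$. Since $J=J_0+J^2$, Nakayama's lemma gives $z\in J$ with $(1-z)J\subset J_0$. Hence $J=J_0+(z)$, and $z(1-z)=\langle x,y\rangle$ for a section $y$ of $V^\vee$. So (\ref{pair}) defines an orthogonal pair with $\cE=V\oplus\cO$ and $Z(\varphi)=Z$.

Choose general elements $\omega_0,\ldots,\omega_e$ in a finite-dimensional space of sections generating $\Lambda^2\cE$. Let $\cY$ be the zero scheme of $\varphi-\sum_l s_l\omega_l\psi$ on $W\times\AAA^{e+1}$. It lies over $W_\psi$. Consider the map $\cO^{e+1}\to\psi^\perp$ given by the sections $\omega_l\psi$, and let $W'\subset W_\psi$ be the locus where it is onto. Then (Y2) holds.

The sections $\omega_l\psi$ are general in a space generating $\psi^\perp$. So the locus where our map has corank $i\geq1$ has codimension at least $i(d+1+i)$. The fibres of $\cY$ over this locus have dimension at most $d+1+i$. This gives (Y3).

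Locally $\cY$ is given by $m$ equations, so all its components have dimension at least $e+1+d$. By (Y2) and (Y3) it therefore has pure codimension $m$, and $[\cY]$ is the class of the pair defining it. This class is pulled back from $W$. Setting $s=0$ gives (Y1).
\end{proof}

\begin{statement}\label{projection}
Let $Z_1$ be a variety of dimension at most $d$, and $Z\subset Z_1$ a smooth open subset. Then there is a radicial morphism $\iota:Z_1\to\PP^{2d+1}$, unramified on $Z$, such that $\iota^*\cO(1)$ is a $p$-th power.
\end{statement}

\begin{proof}
Embed $Z_1$ in some $\PP^n$, $n>2d+1$, by the $p$-th power of a very ample line bundle. The closure of $Z_1$, the closure of the union of its secant lines, and the closure of the union of the tangent spaces of $Z$ all have dimension at most $2d+1$. Project from a linear subspace of codimension $2d+2$ which avoids them. The resulting map is injective on geometric points and on the tangent spaces of $Z$.
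\end{proof}

\end{document}
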